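\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\L{\mathcal{L}}
\def\D{\mathcal{D}}
\def\B{\mathcal{B}}
\def\J{\mathcal{J}}
\def\F{\mathcal{F}}
\def\En{\mathcal{E}}
\def\No{\mathcal{N}}
\def\e{\varepsilon}
\def\av#1{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{hyp}{Hypothesis}

\begin{document}
\title{The Brunet-Derrida correction for noisy Fisher-KPP fronts in periodic and almost periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much a Wright-Fisher noise of variance $1/N$ slows down Fisher-KPP fronts in a one-dimensional almost periodic medium. For periodic coefficients the loss of speed is $K/\ln^2N+O(\ln\ln N/\ln^3N)$, with an explicit $K$. This is the Brunet-Derrida law, proved by Mueller, Mytnik and Quastel for constant coefficients.

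For every almost periodic medium in which the infimum defining the deterministic speed is attained, we identify the order of the loss in terms of a deterministic minimization problem. The law persists in smooth Diophantine quasiperiodic media, but it is false in general: every order $(\ln N)^{-\alpha}$ with $0<\alpha<2$ occurs, and the loss may tend to zero arbitrarily slowly.

The proof tests the stochastic equation against sub and supersolutions built from the exponential solutions of the linearized equation.
\end{abstract}

\noindent{\bf Key-words:} stochastic Fisher-KPP equation, Brunet-Derrida correction, almost periodic media, spreading speed, approximate correctors.

\medskip
\noindent{\bf AMS classification:} 35B15, 35K57, 35R60, 60H15.

\section{Introduction and main results}

\subsection{Introduction}

The subject of this paper is the stochastic Fisher-KPP equation
\begin{equation}\label{eq}
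u_t-\big(a(x)u_x\big)_x=c(x)u(1-u)+\sqrt{\frac{u(1-u)}{N}}\;\dot W,\qquad t>0,\ x\in\R,
\end{equation}
where $\dot W$ is a space-time white noise and the population density $N$ is large. Our standing assumptions are
$$a,\ a',\ c\ \text{ are almost periodic (a.p.)},\qquad \inf_\R a>0,\qquad\inf_\R c>0.$$
The initial datum $u_0:\R\to[0,1]$ is continuous, equal to $1$ near $-\infty$ and to $0$ near $+\infty$.

A bounded continuous function $f$ is a.p.\ when its translates are relatively compact for the uniform norm $\|\cdot\|$. It then has a mean $\av f=\lim_{|y|\to\infty}\frac1y\int_x^{x+y}f$, and the limit is uniform in $x$. We call $AP$ the space of these functions, and $AP^k$ the space of those whose first $k$ derivatives are also a.p. See \cite{Fink} for their basic properties. We write $\D\phi:=(a\phi')'$ and let $P_t$ be the semigroup generated by $\D$, with kernel $p_t(x,y)$.

\begin{defi}
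A \emph{solution} of \eqref{eq} is a continuous adapted random field $u$ with values in $[0,1]$, on a space carrying a filtration $(\F_t)$ and an $(\F_t)$-white noise, such that, with $v:=1-u$,
\begin{equation}\label{mild}
u(t,x)=P_tu_0(x)+\int_0^t\!\!\int_\R p_{t-s}(x,y)\Big(cuv\,dy\,ds+\sqrt{uv/N}\;W(ds\,dy)\Big).
\end{equation}
Its \emph{lower and upper speeds} are
\begin{align*}
w_N^-&:=\sup\Big\{w:\ \lim_{t\to\infty}\int_{-\infty}^{wt}(1-u(t,x))\,dx=0\ \text{ a.s.}\Big\},\\
w_N^+&:=\inf\Big\{w:\ \lim_{t\to\infty}\int_{wt}^{+\infty}u(t,x)\,dx=0\ \text{ a.s.}\Big\}.
\end{align*}
\end{defi}

Clearly $w_N^-\le w_N^+$. Solutions are obtained by the usual approximation argument, see \cite{Shiga}. Our results apply to every solution, so uniqueness plays no role.

When $a\equiv c\equiv1$, the equation without noise spreads at speed $2$, and random travelling fronts for large $N$ were constructed by Mueller and Sowers \cite{MS}. Brunet and Derrida \cite{BD1,BD2} predicted that the noise acts as a cutoff of the reaction at the level $1/N$, and therefore lowers the speed by as much as $\pi^2/\ln^2N$. The equation with a cutoff was analysed in \cite{DPK}. For the stochastic equation, after a first bound by Conlon and Doering \cite{CD}, the conjecture was proved by Mueller, Mytnik and Quastel \cite{MMQ}. They follow the right edge of the support and obtain the remainder $O(\ln\ln N/\ln^3N)$, which is the size of the next term predicted in \cite{BDMM}. B\'erard and Gou\'er\'e \cite{BG} established the analogous law for branching random walks with selection.

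For heterogeneous equations without noise, the speed $w^*$ is well understood. It was found by G\"artner and Freidlin \cite{GF} in periodic and random media, and by Berestycki and Nadin \cite{BN} in a.p.\ media. Nadin and Rossi \cite{NR} constructed transition fronts in a.p.\ media for an interval of speeds starting at $w^*$. It has recently been shown, for $a\equiv 1$, that there are none beyond the other endpoint \cite{LXZZ}.

Much less is known when heterogeneity and noise act together. Hamel, Fayard and Roques \cite{HFR} observed that, in slowly oscillating media, $w^*$ is driven by tails too thin to represent any actual individual. Maillard, Raoul and Tourniaire \cite{MRT} proved for a particle model that the limits of large population and of slow environment do not commute. They conjectured a crossover when the scale of the environment is of order $\ln N$. These works do not give the rate at which $w^*$ is approached in a fixed medium, and to our knowledge this rate was unknown even for periodic coefficients. We find it here in the periodic and a.p.\ cases. Since an a.p.\ medium may oscillate on all scales at once, the answer need not be the one of Brunet and Derrida.

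Our starting point is the method of \cite{NR}. There, the periodic principal eigenfunctions, which have no a.p.\ counterpart in general, are replaced by exponential solutions $\phi_\gamma$ with a.p.\ logarithmic derivative. The front is followed in the variable $\ln(\phi_\gamma e^{\gamma t})$ rather than in a frame of constant speed, and errors are absorbed by bounded approximate correctors. We use these ideas to build sub and supersolutions which are slightly \emph{slower} than $w^*$. We do not compare them with $u$, but insert them in the functional $\exp(-\int u\psi)$. This device comes from the theory of superprocesses, and it yields an exact duality for the KPP equation with branching noise \cite{HT}. For \eqref{eq} it gives inequalities, which replace the comparison and coupling arguments of \cite{MMQ}.

\subsection{Statement of the results}

Let $\L\phi:=(a\phi')'+c\phi$, and let $\lambda_1$ be the infimum of the $\lambda$ for which $\L\phi\le\lambda\phi$ has a positive solution on $\R$. One has $\inf c\le\lambda_1\le\sup c$. We shall use the following result.

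\begin{prop}[{\cite[Proposition 1.3, Lemmas 2.4 and 2.5]{NR}}]\label{NR}
For $\gamma>\lambda_1$, the problem
$$\L\phi_\gamma=\gamma\phi_\gamma\ \text{ in }\R,\qquad\phi_\gamma(0)=1,\qquad\phi_\gamma(-\infty)=0$$
has exactly one positive solution. The function $\sigma_\gamma:=\phi_\gamma'/\phi_\gamma$ is a.p., and $\mu(\gamma):=\av{\sigma_\gamma}$ is positive and concave in $\gamma$.
\end{prop}

We have reflected the space variable with respect to \cite{NR}, because our test functions solve a backward equation. This does not change $\mu$. Indeed, let $\tilde\phi_\gamma$ be the solution decaying at $+\infty$. The Wronskian is a nonzero constant and the logarithmic derivatives are bounded, so $1/(\phi_\gamma\tilde\phi_\gamma)$ is bounded on $\R$ and the two exponential rates agree. The speed of the equation without noise is therefore
$$w^*=\inf_{\gamma>\lambda_1}\frac\gamma{\mu(\gamma)}.$$

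\begin{hyp}\label{H1}
This infimum is attained at some $\gamma^*>\lambda_1$.
\end{hyp}

We show in Lemma \ref{smooth} that $\sigma_\gamma$ is smooth in $\gamma$ and that $\mu''<0$. Thus $\gamma^*$ is the only root of $\mu(\gamma)=\gamma\mu'(\gamma)$, and the a.p.\ function
$$g:=\big(\sigma_\gamma-\gamma\,\partial_\gamma\sigma_\gamma\big)\big|_{\gamma=\gamma^*}$$
has mean zero. Its primitive may nevertheless be unbounded. We measure this by
\begin{equation}\label{defE}
\En(R):=\inf\big\{\av{(g+\chi')^2}:\ \chi\in AP^1,\ \|\chi\|\le R\big\}.
\end{equation}
The function $\En$ is nonincreasing, and it tends to $0$ at infinity by Lemma \ref{corr}. Our main result says that it governs the loss of speed. Throughout the paper,
$$L:=\ln N.$$

\begin{thm}\label{main}
Under Hypothesis \ref{H1}, there is $C>0$, depending only on $a$ and $c$, such that for $N$ large
$$\frac1C\Big(\frac1{L^2}+\En(CL)\Big)\le w^*-w_N^+\le w^*-w_N^-\le C\Big(\frac1{L^2}+\En(L/C)\Big).$$
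\end{thm}

In particular $w_N^\pm\to w^*$, and the loss has the Brunet-Derrida order if and only if $\En(R)=O(R^{-2})$. Below this threshold we also obtain the constant.

\begin{thm}\label{sharp}
Assume Hypothesis \ref{H1} and set
$$K:=\frac{\pi^2}2\,\gamma^*(w^*)^2\,|\mu''(\gamma^*)|.$$
\begin{enumerate}[(i)]
\item If $\En(R)=o(R^{-2})$, then $w_N^\pm=w^*-(K+o(1))/\ln^2N$.
\item If $g$ has a bounded primitive, then
$$w_N^\pm=w^*-\frac K{\ln^2N}+O\Big(\frac{\ln\ln N}{\ln^3N}\Big).$$
\end{enumerate}
\end{thm}

Statement (ii) applies to every periodic medium, see Section \ref{scope}. If $a\equiv c\equiv1$, then $\mu(\gamma)=\sqrt{\gamma-1}$ and $\gamma^*=w^*=2$, which gives $K=\pi^2$. The next theorem shows that the term $\En$ can dominate.

\begin{thm}\label{examples}
Let $a\equiv1$, let $\alpha\in(0,2)$, and let $h$ be a positive function with $h(N)\to0$ as $N\to\infty$. Each of the following holds for some smooth $c$, arbitrarily close to $1$, for which Hypothesis \ref{H1} is satisfied:
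\begin{enumerate}[(i)]
\item $c$ is a uniform limit of periodic functions, and $(w^*-w_N^\pm)(\ln N)^\alpha$ lies between two positive constants for $N$ large;
\item $c$ is a uniform limit of periodic functions, and $w^*-w_N^+\ge h(N)$ for $N$ large;
\item $c$ is analytic and quasiperiodic with two frequencies, and $w^*-w_N^+\ge h(N)$ along a sequence $N\to\infty$.
\end{enumerate}
\end{thm}

The heuristic meaning of $\En$ is the following. The level lines of $\phi_\gamma e^{-\gamma t}$ have equation $\gamma t=\int\sigma_\gamma$, whereas wave packets travel along $t=\int\partial_\gamma\sigma_\gamma$. At $\gamma=\gamma^*$ the two families have the same mean slope, and $\int g$ is their mismatch. A finite population tolerates a mismatch of order $L$ only, and $\En$ is the cost of removing the excess. It is the energy of a taut string, as studied for Brownian paths in \cite{LS}. A similar mismatch produces the random wall of Mallein and Mi\l o\'s \cite{MM} for branching random walks in time-random environments.

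Some questions are not settled here.
\begin{itemize}
\item Is $w_N^-=w_N^+$ for fixed $N$ in every a.p.\ medium?
\item What is the exact equivalent of the loss when $\En(R)$ is not $o(R^{-2})$?
\item How large is the loss in an a.p.\ medium for which Hypothesis \ref{H1} fails?
\end{itemize}

\subsection{Scope of the hypotheses}\label{scope}

Hypothesis \ref{H1} follows from the condition $w^*<\lambda_1/\mu(\lambda_1^+)$ under which fronts are constructed in \cite{NR} (see Lemma 3.2 there). It is equivalent to that condition, because $\mu$ is strictly concave. By \cite[Theorem 1.4]{NR}, it holds whenever $\L$ has a positive a.p.\ eigenfunction, in particular in periodic media and when $c$ is constant. By \cite[Lemma 1.6]{NR}, it holds in any a.p.\ medium once a large constant is added to $c$.

The assumption of Theorem \ref{sharp}(ii) is covered by the next statement, which is proved at the end of Section \ref{lin}. No smallness of the oscillations is required.

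\begin{prop}\label{dioph}
Under Hypothesis \ref{H1}, the function $g$ has a bounded primitive in the following cases:
\begin{enumerate}[(i)]
\item $a$ and $c$ have a common period;
\item $a(x)=\hat a(\omega x)$ and $c(x)=\hat c(\omega x)$, where $\hat a,\hat c\in C^\infty(\R^m/\Z^m)$ and $\omega\in\R^m$ satisfies $|n\cdot\omega|\ge k|n|^{-l}$ for some $k,l>0$ and all $n\in\Z^m\setminus\{0\}$.
\end{enumerate}
\end{prop}

From now on, $C$ denotes positive constants which depend only on $a$ and $c$ and may change from line to line. The number $N$ is always large, and $(f_1,f_2):=\int_\R f_1f_2$.

\section{Properties of the linearized equation}\label{lin}

Fix $\gamma>\lambda_1$ and write $\sigma=\sigma_\gamma$, $\mu=\mu(\gamma)$. Until we set $\gamma=\gamma^*$, constants may also depend on $\gamma$. The Riccati equation
\begin{equation}\label{ric}
(a\sigma)'+a\sigma^2+c=\gamma
\end{equation}
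shows that $\sigma\in AP^1$. Since means are uniform,
\begin{equation}\label{unif}
\int_x^y\sigma\ge\frac\mu2(y-x)-C\qquad\text{for }x\le y.
\end{equation}
Define
$$\B f:=(af)'+2a\sigma f,\qquad \J f(x):=\frac1{a(x)}\int_0^\infty f(x-y)\exp\Big(-2\int_{x-y}^x\sigma\Big)dy.$$

\begin{lem}\label{J}
The operator $\B:AP^1\to AP$ is an isomorphism with inverse $\J$. The operator $\J$ preserves nonnegativity, and $\inf\J f>0$ if $\inf f>0$. Moreover, for each nonnegative $f\in AP$ there is $f^\sharp\in AP$ such that
$$f\le f^\sharp,\qquad\J f^\sharp\le Cf^\sharp,\qquad\|f^\sharp\|\le2\|f\|,\qquad\av{f^\sharp}\le2\av f.$$
\end{lem}

\begin{proof}
By \eqref{unif}, the kernel of $\J$ lies between $e^{-Cy}/C$ and $Ce^{-\mu y}$. For fixed $y$ the integrand is a.p.\ in $x$, so $\J$ is bounded on $AP$ and has the stated positivity properties. Differentiation gives $\B\J f=f$, whence $\J f\in AP^1$. The solutions of $\B f=0$ are the multiples of $1/(a\phi_\gamma^2)$, which is unbounded. Hence $\B$ is injective.

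The bound on the kernel provides $\theta>0$ such that $\|\theta\J f\|\le\|f\|/2$ and $\av{\theta\J f}\le\av f/2$ for all $f\ge0$. We take $f^\sharp:=\sum_{n\ge0}(\theta\J)^nf$, which satisfies $f^\sharp=f+\theta\J f^\sharp$.
\end{proof}

\begin{lem}\label{smooth}
The map $\gamma\mapsto\sigma_\gamma\in AP^1$ is smooth. With $q:=\J1$ and $r:=\J(aq^2)$,
$$\partial_\gamma\sigma_\gamma=q,\qquad\partial_\gamma^2\sigma_\gamma=-2r,\qquad\mu''(\gamma)=-2\av r<0.$$
\end{lem}

\begin{proof}
The function $\rho=a\sigma$ is a zero of the map $\rho\mapsto\rho'+\rho^2/a+c-\gamma$ from $AP^1$ to $AP$. This map is smooth in $\rho$ and in the parameters $(\gamma,1/a,c)\in\R\times AP\times AP$. Its differential in $\rho$ has inverse $a\J$, so the implicit function theorem gives a smooth local branch of zeros. Along this branch $\av{\rho/a}>0$, hence $\exp\int_0^x\rho/a$ is a positive solution vanishing at $-\infty$. By the uniqueness in Proposition \ref{NR}, $\rho/a=\sigma_\gamma$. Differentiating \eqref{ric} gives $\B\partial_\gamma\sigma=1$ and $\B\partial_\gamma^2\sigma=-2aq^2$.
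\end{proof}

In the sequel, except in Section \ref{ex}, we assume Hypothesis \ref{H1} and take $\gamma=\gamma^*$. Thus
$$g=\sigma-\gamma q\in AP^1,\qquad\B q=1,\qquad\B r=aq^2,\qquad\inf q>0.$$
We set $\kappa:=\gamma^2\av r$, so that $K=\pi^2\kappa w^*/\mu$. We also record a consequence of \eqref{ric}:
\begin{equation}\label{conj}
\psi=\phi_\gamma(x)e^{-\gamma s+\Xi(s,x)}\quad\Longrightarrow\quad\frac{\psi_s+\L\psi}\psi=\Xi_s+\B\,\Xi_x+a\,\Xi_x^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{dioph}]
In case (i), $\sigma_\gamma$ is periodic by uniqueness. Hence $g$ is periodic with mean zero.

In case (ii), the line $\omega\R$ is dense in the torus. Each medium $(\hat a,\hat c)(y+\omega\,\cdot)$ is therefore a uniform limit of translates of $(a,c)$, and has the same $\lambda_1$ (see \cite[Section 1.3]{NR}). Call $\sigma_{\gamma,y}$ the corresponding logarithmic derivative. The proof of Lemma \ref{smooth} shows that $\sigma_{\gamma,y}(0)$ is smooth in $(\gamma,y)$, and uniqueness gives $\sigma_{\gamma,0}(x)=\sigma_{\gamma,\omega x}(0)$. So $g(x)=\hat g(\omega x)$, where $\hat g$ is smooth with mean zero. Its Fourier coefficients satisfy $\sum_{n\ne0}|\hat g_n|/|n\cdot\omega|<\infty$, and we integrate term by term.
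\end{proof}

\section{Estimates of the speeds}

\subsection{A preliminary result on approximate correctors}

We need an approximate minimizer in \eqref{defE} for which $g+\chi'$ is uniformly small. We obtain it by penalization. Property (iii) below expresses the classical convex duality for taut strings.

\begin{lem}\label{corr}
For $R$ large there is $\chi\in AP^2$ with $\|\chi\|\le2R$ such that $\xi:=g+\chi'$ belongs to $AP^2$ and satisfies:
\begin{enumerate}[(i)]
\item $\|\xi\|+R\|\xi'\|\to0$ as $R\to\infty$, and $|\xi''|\le C(|\xi'|+R^{-4})$;
\item $\En(2R)\le\av{\xi^2}\le\En(R/2)+2R^{-4}$ and $\av{\xi'^2}\le\av{\xi^2}+CR^{-4}$;
\item $\av{g\xi}\ge\av{\xi^2}+\frac R2\av{|\xi'|}-R^{-4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the odd function
$$\Pi(y):=R^{-2}\big(\ln(1+e^{y-R})-\ln(1+e^{-y-R})\big).$$
For $R$ large it has the following elementary properties:
$$0<\inf\Pi'\le\Pi'\le\min\{2R^{-2},\,|\Pi|+R^{-4}\},\qquad|\Pi|\le R^{-5}\ \text{ on }[-R/2,R/2],$$
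$$|R^2\Pi(y)-(y-R)_+|\le1\quad\text{for }y\ge0.$$
We look for a bounded solution of
\begin{equation}\label{pen}
\chi''+g'=\Pi(\chi)\quad\text{in }\R.
\end{equation}
Let $G:=\int_0^xg$ and $o_R:=\sup_{|x-y|\le R}|G(x)-G(y)|$. Since $\av g=0$, we have $o_R=o(R)$. Let $G_R$ be the mollification of $G$ at scale $R$, and $\chi_0:=G_R-G$. Then $|\chi_0|\le o_R$ and $|\chi_0''+g'|=|G_R''|\le Co_RR^{-2}$. It follows that $\chi_0\pm(R+(C+1)o_R+1)$ are respectively a supersolution and a subsolution of \eqref{pen}. There is a solution $\chi$ between them, and $\|\chi\|\le R+o(R)$.

By the maximum principle,
$$\|\chi(\cdot+x)-\chi(\cdot+y)\|\le(\inf\Pi')^{-1}\|g'(\cdot+x)-g'(\cdot+y)\|,$$
so $\chi$ is a.p. Then $\chi''$ is a.p.\ by \eqref{pen}, and $\chi'$ is a.p.\ because it is uniformly continuous. Furthermore $\xi'=\Pi(\chi)$ and $\xi''=\Pi'(\chi)\chi'$.

The bound on $\chi$ gives $R\|\xi'\|\to0$. Averaging $\xi=(G+\chi)'$ over intervals of length $nR$, we find
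$$\|\xi\|\le\frac{o_R}R+\frac4n+nR\|\xi'\|\qquad\text{for every integer }n\ge1.$$
Hence $\|\xi\|\to0$. In particular $\|\chi'\|\le C$, and (i) follows.

Integration by parts gives $\av{g\xi}=\av{\xi^2}+\av{\chi\Pi(\chi)}$. Since $y\Pi(y)\ge\frac R2|\Pi(y)|-R^{-4}$ for all $y$, this proves (iii).

If $f\in AP^1$ and $\|f\|\le R/2$, then by (iii)
$$\tfrac12\av{(g+f')^2}+\tfrac12\av{\xi^2}\ge\av{(g+f')\xi}=\av{g\xi}-\av{f\xi'}\ge\av{\xi^2}-R^{-4}.$$
This is the upper bound for $\av{\xi^2}$. The lower one holds by the definition of $\En$. Finally, $\av{\xi'^2}=-\av{\xi\xi''}\le CR^{-2}\av{|\xi|}\le\av{\xi^2}+CR^{-4}$.
\end{proof}

\subsection{Construction of the test functions}

We call $\beta\in AP^1$ \emph{admissible} if $\|\beta\|+\|\beta'\|\le\mu/4$. With such a $\beta$ we associate
$$\tau(x):=\frac1\gamma\int_0^x(\sigma+\beta),\qquad z(s,x):=\gamma\big(\tau(x)-s\big),\qquad w_\beta:=\frac\gamma{\mu+\av\beta}.$$
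Then $\tau(x)/x\to1/w_\beta$ as $|x|\to\infty$. By \eqref{unif}, uniformly in $\beta$,
\begin{equation}\label{clock}
|\tau'|+|\tau''|\le C,\qquad\tau(y)-\tau(x)\ge(y-x)/C-C\quad\text{for }x\le y.
\end{equation}

The first construction adapts the sine profile of \cite{BD1}. We raise the sine to a power close to $1$ in order to absorb the first order error terms.

\begin{lem}\label{sine}
There is $\e_0\in(0,1)$ with the following property. Let $0<\e\le1/2$, $\eta>0$, $\chi\in AP^2$ and $\xi:=g+\chi'$ satisfy $\eta+\|\xi\|+\|\xi'\|\le\e_0\e$. For each choice of sign, set $\nu:=1/(1\mp\e)$. Then there is an admissible $\beta$ with
$$|\av\beta-\kappa\eta^2|\le C\big(\e\eta^2+\e^{-1}\av{\xi^2+\xi'^2}\big)$$
such that, for every $z_0\in\R$, the functions $\Theta:=z+\chi-z_0$ and $\psi:=e^z\sin^\nu(\eta\Theta)$ satisfy $1/C\le\Theta_x\le C$ and
$$\pm(\psi_s+\L\psi)\ge\e\eta^2\psi\qquad\text{in }\{0<\eta\Theta<\pi\}.$$
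\end{lem}

\begin{proof}
Let $A\ge1$ be a constant to be chosen, assume $\e_0\le1/A$, and set
$$k:=\big(\e\eta^2+\e^{-1}(\xi^2+\xi'^2)\big)^\sharp,\qquad\beta:=\gamma^2\eta^2r\pm A\J k.$$
Then $\B\beta=\gamma^2\eta^2aq^2\pm Ak$ and $\|k\|\le4\e_0^2\e$. Each of $\eta^2$, $Ak$, $|\xi|$, $|\xi'|$ is at most $2\sqrt{\e k}$. Since $\J k\le Ck$, we obtain
\begin{equation}\label{small}
|\beta|+|\beta'|+|\xi|+|\xi'|\le C\sqrt{\e k}\le C\e_0\e,
\end{equation}
with $C$ independent of $A$ and $\e_0$. For $\e_0$ small, $\beta$ is therefore admissible and $\Theta_x=\gamma q+\xi+\beta$ lies in $[1/C,C]$.

We apply \eqref{conj} with $\Xi=\int_0^x\beta+F(\Theta)$, where $F(y):=\nu\ln\sin(\eta y)$. We have $F''+F'^2=-\nu\eta^2\pm\e F'^2$ and $\Theta_s+\B\Theta_x=\B(\xi+\beta)$. Hence
$$\frac{\psi_s+\L\psi}\psi=\pm Ak+a\eta^2\big(\gamma^2q^2-\nu\Theta_x^2\big)+a\beta^2+bF'\pm\e a\Theta_x^2F'^2,$$
where $b:=\B(\xi+\beta)+2a\beta\Theta_x$. By \eqref{small}, the second term is at most $C\e\eta^2\le Ck$ in absolute value, the third is at most $Ck$, and $b^2\le C\e k$. Young's inequality then gives $|bF'|\le\e a\Theta_x^2F'^2+Ck$. Consequently
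$$\pm(\psi_s+\L\psi)\ge(A-C)k\psi,$$
and we choose $A=C+1$. The estimate of $\av\beta$ follows from Lemma \ref{J}.
\end{proof}

The second construction lets the exponent vary slowly in space. It is the one that detects $\En$ from below.

\begin{lem}\label{boost}
There is $\e_1\in(0,1/4]$ with the following property. If $\zeta\in AP^2$ and $\|\zeta\|+L\|\zeta'\|+L\|\zeta''\|\le\e_1$, then there is an admissible $\beta$ with
$$\av\beta\ge\av{g\zeta}-C\av{\zeta^2+L|\zeta'|+L|\zeta''|}$$
such that $\Psi:=e^{(1-\zeta)z}$ satisfies $\Psi_s+\L\Psi\le0$ and $|\Psi_x|\le C\Psi$ in $\{|z|\le2L\}$.
\end{lem}

\begin{proof}
Set
$$k:=\big(\zeta^2+L|\zeta'|+L|\zeta''|\big)^\sharp,\qquad\beta:=\frac{g\zeta-A\J k}{1-\zeta}.$$
Then $\|k\|\le2\e_1$, and $\beta$ is admissible if $\e_1$ is small in terms of $A$. For $\Xi=\int_0^x\beta-\zeta z$ we have
$$\Xi_s=\gamma\zeta,\qquad\Xi_x=-\gamma q\zeta-A\J k-\zeta'z.$$
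Since $\B(q\zeta)=\zeta+aq\zeta'$, formula \eqref{conj} gives, for $|z|\le2L$,
$$\frac{\Psi_s+\L\Psi}\Psi=-Ak-\gamma aq\zeta'-\B(\zeta'z)+a\,\Xi_x^2\le\big(-A+C+CA^2\e_1\big)k.$$
This is nonpositive if we first fix $A$ large and then $\e_1$ small. The remaining assertions follow from the formulas for $\Xi_x$ and $\beta$ and from Lemma \ref{J}.
\end{proof}

\subsection{From supersolutions to upper bounds}

We begin with some standard facts. The kernel $p_t$ is symmetric and $P_t1=1$. By Aronson's bound \cite{Ar} and interior gradient estimates,
\begin{equation}\label{gauss}
p_t(x,y)+\sqrt t\,|\partial_xp_t(x,y)|\le Ct^{-1/2}e^{-|x-y|^2/(Ct)},\qquad0<t\le1.
\end{equation}
From \eqref{mild} we get $\E u(t)\le e^{t\|c\|}P_tu_0$. Thus $\E u(t,x)$ decays faster than any exponential as $x\to+\infty$, locally uniformly in $t$.

Let $\psi=\psi(s,x)\ge0$ be of class $C^1$, with $\psi_{xx}\in L^1_{loc}(\R^2)$. Assume that, locally uniformly in $s$, it vanishes for $x$ near $-\infty$ and equals a fixed constant for $x$ near $+\infty$. The weak form of \eqref{mild} (see \cite{Shiga}) extends to $\psi$ by mollification and truncation. Set $Y_t:=(u(t),\psi(t))$. By It\^o's formula, $e^{-Y_t}$ is the sum of a martingale and of the time integral of its \emph{drift}
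\begin{equation}\label{ito}
-e^{-Y_t}\Big[(u,\psi_s+\D\psi)+\Big(uv,\,c\psi-\frac{\psi^2}{2N}\Big)\Big].
\end{equation}

We shall apply the maximal inequality to two nonnegative supermartingales whose paths are lower semicontinuous, by Fatou's lemma. This is legitimate because their suprema can be computed along a countable dense set of times.

The next criterion plays the role of the comparison problem with small boundary flux in \cite{MMQ}.

\begin{prop}\label{upper}
Let $\beta$ be admissible, $-L\le z_-<z_+\le2L$ and $M:=2N\|c\|$. Let $\Psi>0$ be of class $C^2$ near $\Sigma:=\{z_-\le z\le z_+\}$. Assume that
$$\Psi_s+\L\Psi\le0\quad\text{and}\quad|\Psi_x|\le C\Psi\quad\text{in }\Sigma,$$
that $\Psi<L^{-5}$ on $\{z=z_-\}$, and that $\Psi>2M$ on $\{z=z_+\}$. Then $w_N^+\le(1+CL^{-3})w_\beta$.
\end{prop}

\begin{proof}
Choose a nondecreasing $H\in C^2([0,\infty))$ which vanishes on $[0,L^{-5}]$, satisfies $|H''|\le CL^5$ on $[L^{-5},2L^{-5}]$, is the identity on $[2L^{-5},M]$, is concave on $[M,\infty)$ and is constant on $[2M,\infty)$. Define $\psi:=H(\Psi)$ in $\Sigma$, $\psi:=0$ where $z<z_-$, and $\psi:=H(2M)$ where $z>z_+$. This function is of class $C^2$, and
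$$\psi_s+\D\psi\le-c\Psi H'(\Psi)+aH''(\Psi)\Psi_x^2\quad\text{in }\Sigma.$$
Moreover $c\psi-\psi^2/(2N)\le0$ where $\psi\ge M$. Examining each range of $\Psi$, we find
\begin{equation}\label{glob}
\psi_s+\D\psi+\Big(c\psi-\frac{\psi^2}{2N}\Big)_+\le CL^{-5}\,\mathbf 1_\Sigma\quad\text{in }\R^2.
\end{equation}

Let $\ell:=3L/\gamma$. If $(s,x)\in\Sigma$, then $z(s-\ell,x)\ge2L$ and so $\psi(s-\ell,x)\ge1$. By \eqref{clock}, the sections of $\Sigma$ at fixed $s$ have measure at most $CL$. Therefore
$$(u,\mathbf 1_\Sigma(s,\cdot))\le\min\big\{CL,\,(u,\psi(s-\ell))\big\}\le CL\big(1-e^{-(u,\psi(s-\ell))}\big).$$
Now set
$$y_t(s):=1-e^{-(u(t),\psi(s+t))},\qquad Q_t:=\int_\R e^{s/\ell}y_t(s)\,ds.$$
The decay of $\E u$ shows that $\E Q_t$ is locally bounded. By \eqref{ito} and \eqref{glob}, the drift of $t\mapsto y_t(s)$ is at most $CL^{-4}y_t(s-\ell)$. We take conditional expectations and integrate in $s$. This gives, for $t_0\le t$ and some constant $C_*$,
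$$\E[Q_t|\F_{t_0}]\le Q_{t_0}+C_*L^{-4}\int_{t_0}^t\E[Q_{t'}|\F_{t_0}]\,dt'.$$
By Gronwall's lemma, $e^{-C_*L^{-4}t}Q_t$ is a nonnegative supermartingale. It is thus a.s.\ bounded.

If $s\le s_0$ and $\tau(x)\ge s_0+t+\ell$, then $\psi(s+t,x)\ge1$. Restricting the integral defining $Q_t$ to $[s_0-1,s_0]$, we obtain
$$1-\exp\Big(-\int_{\{\tau\ge s_0+t+\ell\}}u(t,x)\,dx\Big)\le e^{(1-s_0)/\ell}Q_t.$$
For $s_0=2C_*\ell L^{-4}t$, the right-hand side tends to $0$ a.s. Since $\tau(x)/x\to1/w_\beta$, the result follows.
\end{proof}

\subsection{From subsolutions to lower bounds}

This section is devoted to the following criterion.

\begin{prop}\label{lower}
Let $\beta$ be admissible, and let $\psi\in C^1(\R^2)$, with $\psi_{xx}\in L^1_{loc}$, satisfy:
\begin{enumerate}[(a)]
\item $0\le\psi\le NL^{-3}$, $\psi=0$ outside $\{0\le z\le L\}$, and $\psi(s,\cdot)\not\equiv0$ for every $s$;
\item $\psi_s+\L\psi\ge L^{-3}\psi$ a.e.;
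\item $\int_{|y-x|\le L^{-13}}\psi(s,y)\,dy\ge L^{10}$ whenever $\psi(s,x)>0$.
\end{enumerate}
Then $w_N^-\ge(1-12L^{-3})w_\beta$, provided $N$ exceeds a threshold depending only on $a$ and $c$.
\end{prop}

We need two lemmas on the stochastic equation. They hold for any continuous initial datum with values in $[0,1]$. They also hold conditionally on $\F_{t_0}$ when $t_0$ is taken as the origin of time. We write $V(t):=P_tv(0)$ and, for a given $t\ge1$,
$$\No(x):=\int_{t-1}^t\!\int_\R p_{t-s}(x,y)\sqrt{uv/N}\;W(ds\,dy).$$

\begin{lem}\label{reg}
Let $t\ge1$ and let $I$ be an interval of length $|I|\ge1$. With probability at least $1-C|I|e^{-N/C}$, for all $x,x'\in I$,
$$|u(t,x)-u(t,x')|\le C|x-x'|^{1/3},\qquad v(t,x)\le P_1v(t-1)(x)+\tfrac14.$$
\end{lem}

\begin{proof}
Write \eqref{mild} starting from time $t-1$. By \eqref{gauss}, $u(t)-\No$ is $C$-Lipschitz. Moreover $v(t)\le P_1v(t-1)-\No$. The quadratic variation of the martingale defining $\No(x)$ is at most $C/N$. That of $\No(x)-\No(x')$ is at most
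$$\frac CN\int_0^1\min\{s^{-1/2},|x-x'|^2s^{-3/2}\}\,ds\le\frac{C|x-x'|}N.$$
By the exponential martingale inequality, $|\No|$ exceeds $1/100$ at a given integer with probability at most $2e^{-N/C}$. Likewise, its increment over a given dyadic interval of length $2^{-j}$ exceeds $2^{-j/3}/100$ in absolute value with probability at most $2\exp(-N2^{j/3}/C)$. We sum over the integers and the dyadic intervals, $j\ge0$, within distance $1$ of $I$. Outside the resulting event, dyadic chaining gives $|\No|\le1/4$ and $|\No(x)-\No(x')|\le C|x-x'|^{1/3}$ on $I$.
\end{proof}

The second lemma will be used far behind the front. It is important there that the error is proportional to $V$.

\begin{lem}\label{left}
If $t\ge1$ and $V(t,x)\le1/N$, then
$$\E(uv)(t,x)\ge\tfrac12\E v(t,x)-e^{-L^5}V(t,x).$$
\end{lem}

\begin{proof}
Write $V=V(t,x)$, $v=v(t,x)$ and $U:=P_1v(t-1)(x)\in[0,1]$. By \eqref{mild},
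$$U=V-\int_0^{t-1}\!\!\int_\R p_{t-s}(x,y)\,(cuv)(s,y)\,dy\,ds+X,$$
where $X$ is the final value of a martingale with quadratic variation $[X]=N^{-1}\iint p_{t-s}^2\,uv$. Since $p_{t-s}\le C$ for $t-s\ge1$, the double integral above is at least $\frac\Lambda2[X]$, with $\Lambda=N/C\le N$. Hence
$$\E e^{\Lambda(U-V)}\le\E e^{\Lambda X-\Lambda^2[X]/2}\le1.$$
Let $\delta:=e^{-\|c\|}/4$. Markov's inequality and $\Lambda V\le1$ give
$$\P(U>\delta)\le\frac{e^{\Lambda V}-1}{e^{\Lambda\delta}-1}\le e^{-L^5}V.$$

Next, since $0\le cuv\le\|c\|v$, formula \eqref{mild} yields
$$e^{-\|c\|s}P_sv(t-1)\le\E[v(t-1+s)|\F_{t-1}]\le P_sv(t-1)\qquad\text{for }s\ge0.$$
The first inequality gives $\E U\le e^{\|c\|}\E v$. The second one, together with $p_s\le Cs^{-1/2}$, gives $\E[\No(x)^2|\F_{t-1}]\le CU/N$. As $0\le v\le U-\No(x)$, we get
$$\E v^2\le\E U^2+\frac CN\E U\le2\delta\,\E U+\P(U>\delta)\le\tfrac12\E v+e^{-L^5}V.$$
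This is the claim, because $uv=v-v^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Set
$$\lambda:=N^{-3},\qquad T:=L^4/\lambda,\qquad\varrho(x):=e^{-\lambda\tau(x)},\qquad Z_t:=(v(t),\varrho).$$
By \eqref{clock}, $|\D\varrho|\le C_1\lambda\varrho$ for some constant $C_1$. Hence $P_t\varrho\le e^{C_1\lambda t}\varrho$, and $e^{-C_1\lambda t}Z_t$ is a supermartingale. We have $Z_0<\infty$. Also $Z_t>0$ a.s., since $u(t)$ is integrable at $+\infty$. We claim that
\begin{equation}\label{contr}
\E[Z_{t_0+T}|\F_{t_0}]\le N^{10}e^{-\lambda T}Z_{t_0}=e^{-\lambda(1-10L^{-3})T}Z_{t_0}\qquad\text{for all }t_0\ge0.
\end{equation}

Let us first see why this suffices. We iterate \eqref{contr}, use the maximal inequality on each interval $[jT,(j+1)T]$, and apply the Borel-Cantelli lemma. This shows that a.s.\ $Z_t=O(e^{-\lambda(1-11L^{-3})t})$. Then
$$\int_{\{\tau\le(1-12L^{-3})t\}}v(t,x)\,dx\le e^{\lambda(1-12L^{-3})t}Z_t\to0\quad\text{a.s.},$$
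which proves the proposition.

To prove \eqref{contr}, we condition on $\F_{t_0}$ and take $t_0$ as the origin of time. Replacing $\tau$ by $\tau-n$ and $\psi(s,x)$ by $\psi(s+n,x)$ preserves \eqref{clock} and (a)--(c), and it multiplies $Z$ by $e^{\lambda n}$. With a suitable $\F_{t_0}$-measurable integer $n$, we may thus assume that $\lambda/2\le Z_0\le\lambda$. Since $p_1(x,y)\le C\varrho(y)/\varrho(x)$, we then have, for $t\ge1$,
\begin{equation}\label{V}
(V(t),\varrho)\le\lambda e^{C_1\lambda t},\qquad V(t,x)\le C\lambda e^{\lambda(C_1t+\tau(x))}.
\end{equation}
By \eqref{clock} and (a), there is a constant $C_0$ such that, for every $x$, the support of $\psi(\tau(x),\cdot)$ is contained in $I_x:=[x-C_0L,x+C_0L]$.

\medskip
\noindent\emph{Step 1: no interval behind the front is empty.} We show that
\begin{equation}\label{occ}
\P\Big(\int_{I_x}u(t)\le\frac1N\Big)\le e^{-L^5}\qquad\text{if }1\le t\le T\text{ and }\tau(x)\le t.
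\end{equation}
Let $s_0:=\tau(x)-t\le0$ and $Y_s:=(u(s),\psi(s_0+s))$ for $s\in[1,t]$. Let $\Omega_s$ be the event of Lemma \ref{reg} at time $s$, for an interval of length $CL$ containing the $1$-neighbourhood of the support of $\psi(s_0+s,\cdot)$. By \eqref{ito}, (a) and (b), the drift of $e^{-Y_s}$ is at most
$$e^{-Y_s}\big(u\psi,\,cu-\tfrac12L^{-3}\big)\le CY_se^{-Y_s}\le Ce^{-Y_s/2}.$$
It can be positive only if $u(s,y)>L^{-4}$ at some point $y$ where $\psi(s_0+s,y)>0$. On $\Omega_s$, we then have $u(s)\ge L^{-4}/2$ within distance $L^{-13}$ of $y$, and so $Y_s\ge L^6/2$ by (c). The expected drift is therefore at most
$$Ce^{-L^6/4}+CLe^{-N/C}\le Ce^{-L^6/4}.$$
On the support of $\psi(s_0+1,\cdot)$ we have $\tau\le CL$, hence $V(1)\le1/4$ by \eqref{V}. On $\Omega_1$ this gives $u(1)\ge1/2$ on that support, and $Y_1\ge L^{10}/2$. Altogether,
$$\E e^{-Y_t}\le CTe^{-L^6/4}\le e^{-L^5-1}.$$
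The event in \eqref{occ} implies $Y_t\le1$, so \eqref{occ} follows from Markov's inequality.

\medskip
\noindent\emph{Step 2: a lower bound for the reaction.} We show that, for $1\le t\le T$,
\begin{equation}\label{react}
\E\big((cuv)(t),\varrho\big)\ge2N^{-2}\,\E Z_t-C\lambda^{-1}e^{-\lambda t}.
\end{equation}
Tile $\R$ with intervals $I=I_x$. On each of them $\varrho$ varies by a factor at most $2$. By \eqref{clock}, for every $y\in\R$ the tiles with $\tau(x)\ge y$ satisfy $\sum\int_I\varrho\le C\lambda^{-1}e^{-\lambda y}$. We estimate
$$\Delta_I:=2N^{-2}\,\E\int_Iv\varrho-\E\int_Icuv\varrho$$
in three regions.

If $\tau(x)>t$, we use $\Delta_I\le\int_I\varrho$. These tiles contribute at most $C\lambda^{-1}e^{-\lambda t}$.

If $\tau(x)<-C_1T$, then $V(t)\le C\lambda\le1/N$ on $I$ by \eqref{V}. Lemma \ref{left} gives $\Delta_I\le Ce^{-L^5}\int_IV(t)\varrho$. These tiles contribute at most $Ce^{-L^5+C_1L^4}$.

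If $-C_1T\le\tau(x)\le t$, then, outside an event of probability $2e^{-L^5}$, we have $\int_Iu>1/N$ and the H\"older bound of Lemma \ref{reg} holds on $I$. Three cases may then occur:
\begin{itemize}
\item $u\ge1/2$ on $I$, and then $\int_Iuv\ge\frac12\int_Iv$;
\item $u\le1/2$ on $I$, and then $\int_Iuv\ge1/(2N)$;
\item $u=1/2$ somewhere in $I$, and then $\int_Iuv\ge1/C$ by the H\"older bound.
\end{itemize}
Since $\int_Iv\le CL$, in all cases $\int_Iuv\ge(CNL)^{-1}\int_Iv$, and so $\int_Icuv\varrho\ge2N^{-2}\int_Iv\varrho$. Hence $\Delta_I\le2e^{-L^5}\int_I\varrho$. These tiles contribute at most $C\lambda^{-1}e^{-L^5+C_1L^4}$.

Because $e^{-\lambda t}\ge e^{-L^4}$, the three bounds add up to \eqref{react}.

\medskip
\noindent\emph{Step 3: conclusion.} The function $f(t):=\E Z_t$ is locally bounded, and $|\varrho'|+|\varrho''|\le C\varrho$. By truncation we may thus use $\varrho$ as a test function in the equation for $\E v$. With \eqref{react}, this gives, a.e.\ in $[1,T]$,
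$$f'=\E(v,\D\varrho)-\E(cuv,\varrho)\le-2\lambda f+C\lambda^{-1}e^{-\lambda t},$$
since $2N^{-2}\ge(C_1+2)\lambda$. As $f(1)\le C\lambda$, we obtain $f(T)\le C\lambda^{-2}e^{-\lambda T}\le CN^9e^{-\lambda T}Z_0$. This proves \eqref{contr}.
\end{proof}

\subsection{Asymptotics of the speeds}

We first apply the two criteria to the functions of Lemma \ref{sine}. Define $d^\pm$ by $w_N^\pm=\gamma/(\mu+d^\pm)$, so that
\begin{equation}\label{d}
d^+\le d^-,\qquad w^*-w_N^\pm=\frac{w^*d^\pm}{\mu+d^\pm}.
\end{equation}
This requires $w_N^->0$. That inequality is part of statement (i) below, whose assumptions are checked for all large $N$ at the start of the proof of Theorem \ref{main}.

\begin{lem}\label{both}
Let $0<\e\le1/2$, $\chi\in AP^2$ and $\xi:=g+\chi'$ satisfy $8/L+\|\xi\|+\|\xi'\|\le\e_0\e$. Set $S:=\|\chi\|$.
\begin{enumerate}[(i)]
\item If $S\le L/8$, then $w_N^->0$ and
$$d^-\le\frac{(1+C\e)\kappa\pi^2}{(L-55\ln L-2S)^2}+\frac C\e\av{\xi^2+\xi'^2}+\frac C{L^3}.$$
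\item If $S\le L^{3/2}$, then
$$d^+\ge\frac{(1-C\e)\kappa\pi^2}{(L+8\ln L+2S+2)^2}-\frac C\e\av{\xi^2+\xi'^2}-\frac C{L^3}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use Lemma \ref{sine} with the upper sign, so that $1<\nu\le2$, and with
$$\pi/\eta=L-55\ln L-2S,\qquad z_0=52\ln L+S.$$
Note that $1/L\le\eta\le8/L$. Extend $\psi$ by zero outside $\{0<\eta\Theta<\pi\}$. Since $\nu>1$ and $\Theta_x\ge1/C$, the extension is of class $C^1$ and $\psi_{xx}\in L^1_{loc}$.

Where $\psi>0$ we have $52\ln L<z<L-3\ln L$, which gives condition (a) of Proposition \ref{lower}. Condition (b) holds because $\e\eta^2\ge\eta^3\ge L^{-3}$. If $\psi(s,x)>0$, then $[x-L^{-13},x+L^{-13}]$ contains an interval of length $L^{-13}/2$ on which $\Theta$ lies in $(0,\pi/\eta)$, at distance at least $L^{-13}/C$ from the endpoints. There $\psi\ge L^{52}(L^{-14}/C)^2$. The integral in (c) is thus at least $L^{11}/C\ge L^{10}$.

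Proposition \ref{lower} yields $w_N^->0$ and $d^-\le\av\beta+CL^{-3}$. We conclude with the estimate of $\av\beta$ in Lemma \ref{sine}.

(ii) Let $z_-:=-6\ln L$ and $z_+:=L+2\ln L$. Use Lemma \ref{sine} with the lower sign, so that $\nu<1$, and with
$$\pi/\eta=L+8\ln L+2S+2,\qquad z_0=z_--S-1.$$
Call $\Psi$ the resulting function. In $\{z_-\le z\le z_+\}$ we have $1\le\Theta\le\pi/\eta-1$. Hence $\eta|\cot(\eta\Theta)|\le1$, so $|\Psi_x|\le C\Psi$, and also $e^zL^{-3/2}/C\le\Psi\le e^z$. It follows that $\Psi\le L^{-6}$ on $\{z=z_-\}$ and $\Psi\ge NL^{1/2}/C$ on $\{z=z_+\}$. Proposition \ref{upper} yields $d^+\ge\av\beta-CL^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\chi$ from Lemma \ref{corr} with $R=L/16$. For $N$ large, Lemma \ref{both}(i) applies with $\e=1/2$. It gives $w_N^->0$ and
$$d^-\le C\big(L^{-2}+\En(L/32)\big).$$

For the other bound, take $\chi$ from Lemma \ref{corr} with $R=\Gamma L$, and set $\zeta:=\theta\xi$. The constants $\Gamma\ge1$ and $\theta\in(0,1)$ will be chosen in a moment. By Lemma \ref{corr}(i), Lemma \ref{boost} applies for $N$ large. The function $\Psi$ it provides is at most $N^{-3/4}$ on $\{z=-L\}$ and at least $N^{3/2}$ on $\{z=2L\}$. Proposition \ref{upper} and Lemma \ref{corr} then give
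$$d^+\ge\theta(1-C_2\theta)\av{\xi^2}+\theta L\Big(\frac\Gamma2-C_2\Big)\av{|\xi'|}-C_2L^{-3},$$
with $C_2\ge1$ independent of $\Gamma$ and $\theta$. We choose $\Gamma=2C_2$ and $\theta=1/(2C_2)$, and obtain
\begin{equation}\label{one}
d^+\ge\av{\xi^2}/C-CL^{-3}.
\end{equation}
We next apply Lemma \ref{both}(ii) with the same $\chi$ and a small fixed $\e$. Using Lemma \ref{corr}(ii), we find
\begin{equation}\label{two}
d^+\ge L^{-2}/C-C\av{\xi^2}.
\end{equation}
Adding a large fixed multiple of \eqref{one} to \eqref{two} gives $Cd^+\ge L^{-2}+\av{\xi^2}$ for $N$ large. Since $\av{\xi^2}\ge\En(2\Gamma L)$, the theorem follows from \eqref{d} and the monotonicity of $\En$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Fix a small $\e$ and take $\chi$ from Lemma \ref{corr} with $R=\e L$. Then $S\le2\e L$ and $\av{\xi^2+\xi'^2}=o(L^{-2})$. Lemma \ref{both} gives $\limsup_{N\to\infty}|L^2d^\pm-\kappa\pi^2|\le C\e$. We let $\e\to0$, and use \eqref{d} and $K=\pi^2\kappa w^*/\mu$.

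(ii) By the Bohl-Bohr theorem \cite{Fink}, the bounded function $\chi:=-\int_0^xg$ is a.p. It thus belongs to $AP^2$, and $\xi\equiv0$. Lemma \ref{both} with $\e=(\ln L)/L$ gives $d^\pm=\kappa\pi^2L^{-2}+O(L^{-3}\ln L)$, and we conclude by \eqref{d}.
\end{proof}

\subsection{Proof of Theorem \ref{examples}}\label{ex}

\begin{proof}
We prescribe $g$ first and recover $c$ from it. Let $\omega_k\in(0,1)$ be distinct frequencies, and let $b_k>0$ have a small sum. Define
$$g_0(x):=\sum_{k\ge1}b_k\cos(\omega_kx),\quad q:=\frac{\sqrt{4+g_0^2}-g_0}4,\quad\sigma:=\frac{1-q'}{2q},\quad c:=2-\sigma'-\sigma^2.$$
These functions are smooth and a.p. As $\sum b_k\to0$, we have $q\to1/2$, $\sigma\to1$ and $c\to1$ uniformly. In particular $\lambda_1\le\sup c<2$, and $\sigma=\sigma_2$ by Proposition \ref{NR}. Since $q'+2\sigma q=1$, Lemmas \ref{J} and \ref{smooth} give $q=\partial_\gamma\sigma_\gamma|_{\gamma=2}$.

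The identity $\frac1{2q}-2q=g_0$ shows that
$$\sigma-2q=g_0-\tfrac12(\ln q)'.$$
Taking means, we get $\mu(2)=2\mu'(2)$. By concavity, $\mu(\gamma)\le\gamma\mu(2)/2$ for all $\gamma>\lambda_1$. So Hypothesis \ref{H1} holds with $\gamma^*=2$, and $g=g_0-\frac12(\ln q)'$ with $\|\frac12\ln q\|\le1$.

Let $R\ge1$ and let $\chi$ be a competitor in \eqref{defE}. Integration by parts gives
$$\av{(g+\chi')\cos(\omega_k\,\cdot)}\ge b_k/2-2R\omega_k.$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{Elow}
\En(R)\ge b_k^2/16\qquad\text{if }8R\omega_k\le b_k.
\end{equation}
On the other hand, the choice $\chi=\frac12\ln q-\sum_{k\le n}\frac{b_k}{\omega_k}\sin(\omega_kx)$ shows that
\begin{equation}\label{Eup}
\En(R)\le\sum_{k>n}b_k^2\qquad\text{if }1+\sum_{k\le n}\frac{b_k}{\omega_k}\le R.
\end{equation}
In the three constructions below, $\delta>0$ is small.

(i) Take $\omega_k=2^{-k}$ and $b_k=\delta2^{-\vartheta k}$, with $\vartheta=\alpha/(2+\alpha)$. We use \eqref{Elow} and \eqref{Eup} with $2^{(1-\vartheta)k}$ and $2^{(1-\vartheta)n}$ of order $R$. This shows that $\En(R)$ is of exact order $R^{-2\vartheta/(1-\vartheta)}=R^{-\alpha}$, and Theorem \ref{main} gives the claim. Truncating the series shows that $c$ is a uniform limit of periodic functions.

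(ii) Take $b_k=\delta2^{-k}$. Choose $N_k\nearrow\infty$ such that $h\le b_k^2/k$ on $[N_k,\infty)$. Then choose a decreasing sequence $\omega_k$ of powers of $1/2$ with $8\omega_k\ln^2N_{k+1}\le b_k$. Let $C$ be the constant of Theorem \ref{main} for the resulting medium. For $k$ large and $N_k\le N\le N_{k+1}$, we have $CL\le\ln^2N_{k+1}$. By \eqref{Elow},
$$w^*-w_N^+\ge\frac{b_k^2}{16C}\ge h(N).$$

(iii) We construct an irrational $\omega\in(0,1)$ through the convergents $m_k/n_k$ of its continued fraction, and take $b_k=\delta e^{-n_k}$ and $\omega_k=|n_k\omega-m_k|$. The $\omega_k$ are decreasing and $\omega_k<1/n_{k+1}$. Once $n_k$ is known, pick $N_k\ge k$ with $h(N_k)\le b_k^2/k$. Then pick the next partial quotient so large that $8\ln^2N_k\le b_kn_{k+1}$. As in (ii), $w^*-w_{N_k}^+\ge h(N_k)$ for $k$ large. Finally, $g_0(x)=\hat g_0(x,\omega x)$, where
$$\hat g_0(y_1,y_2):=\delta\sum_{k\ge1}e^{-n_k}\cos(n_ky_2-m_ky_1)$$
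is periodic and analytic on $\R^2$. The explicit formulas above show that $c$ has the same form.
\end{proof}

\end{document}
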